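# The self-energy and effective mass of the Pauli–Fierz electron in the ultraviolet limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state energy of the spinless Pauli–Fierz Hamiltonian with charge $e$ and ultraviolet cutoff $\Lambda$ is asymptotic to $c_*e^{4/7}\Lambda^{12/7}$, with an explicit constant $c_*$. This settles the one-particle spinless self-energy problem of Lieb and Loss. We also prove that, for every fixed charge, the effective mass diverges at least as a power of $\Lambda$. Both proofs use Hiroshima's rotation of Fock space, which turns the magnetic coupling into a shift.

## 1. The problem and the results

Let $\mathfrak h\subset L^2(\mathbb R^3;\mathbb C^3)$ be the space of divergence-free fields and $\mathcal F$ its bosonic Fock space, with vacuum $\Omega$. Put $\omega=|k|$, $H_f=d\Gamma(\omega)$ and $P_f=d\Gamma(k)$. For real $f\in\mathfrak h$ in the appropriate domains, let
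$$
\Phi(f)=\frac{a^*(\omega^{-1/2}f)+a(\omega^{-1/2}f)}{\sqrt2},\qquad
\Pi(f)=i\,\frac{a^*(\omega^{1/2}f)-a(\omega^{1/2}f)}{\sqrt2}.
$$
Then $[\Phi(g),\Pi(f)]=i\langle g,f\rangle$.

Let $\mathsf P$ be the projection with Fourier symbol $1_{|k|\le\Lambda}(1-k\otimes k/|k|^2)$. Define $G_{x,\alpha}\in\mathfrak h$ by $\langle G_{x,\alpha},f\rangle=(\mathsf Pf)_\alpha(x)$ for $\alpha=1,2,3$, and put $A_\alpha(x)=\Phi(G_{x,\alpha})$. The Hamiltonian and its fibers are
$$
H_\Lambda=\tfrac12(-i\nabla-eA(x))^2+H_f,\qquad
H_\Lambda(p)=\tfrac12(p-P_f-eA(0))^2+H_f .
$$
This is the model of the source paper [H] with sharp cutoff. Write $E_\Lambda$ and $E_\Lambda(p)$ for the bottoms of their spectra, and set
$$
\frac1{m_{\rm eff}}=\limsup_{p\to0}\frac{2(E_\Lambda(p)-E_\Lambda(0))}{|p|^2}.
$$
This is the usual effective mass whenever $E_\Lambda(\cdot)$ is twice differentiable at $0$.

### Best previous results

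I quote the literature from memory.

* Lieb and Loss [LL] proved $c\,e\Lambda^{3/2}\le E_\Lambda\le Ce^{4/7}\Lambda^{12/7}$ for large $\Lambda$, and suggested that $12/7$ is the true exponent.
* Bach and Hach [BH] found the exact $\Lambda^{12/7}$ asymptotics of the infimum over *product states*, in terms of the variational problem (4) below. For $E_\Lambda$ this gives only an upper bound. I know of no improvement of the exponent $3/2$ in the lower bound.
* The effective mass is controlled at fixed cutoff and small charge [BCFS]. Its perturbative coefficients of orders $e^2$ and $e^4$ grow like $\log\Lambda$ and $\Lambda^{1/2}$, and a power law at fixed charge has been conjectured [HS, S]. I know of no previous proof that $m_{\rm eff}$ is unbounded at fixed charge.

### New results

Let $\zeta=4.4934\ldots$ be the first positive solution of $\tan\zeta=\zeta$, and put
$$
c_*=\frac74\Big(\frac25\Big)^{5/7}\Big(\frac{\zeta}{3\pi}\Big)^{6/7}\approx0.482 .
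$$
Fix any $e>0$. There are $C,\Lambda_0<\infty$, depending only on $e$, such that the following hold for $\Lambda\ge\Lambda_0$.

**Theorem 1 (self-energy).**
$$
\big|E_\Lambda-c_*e^{4/7}\Lambda^{12/7}\big|\le C\Lambda^{12/7-1/42}.
$$
The same estimate holds for $E_\Lambda(0)$.

**Theorem 2 (effective mass).** For all $p\in\mathbb R^3$,
$$
0\le E_\Lambda(p)-E_\Lambda(0)\le C\Lambda^{-1/42}|p|^2 .
$$
In particular, $m_{\rm eff}\ge(2C)^{-1}\Lambda^{1/42}$.

The new statements are the lower bound in Theorem 1 and the upper bound in Theorem 2. I do not claim that the exponent $1/42$ is optimal.

### Method and quoted results

The idea taken from [H] is that conjugation by $\vartheta=e^{i\pi \mathcal N/2}$, with $\mathcal N$ the number operator, turns magnetic phases into shifts. In [H] this makes the functional integral at $p=0$ positive. Here we use it to turn the covariant derivative into a *real vector field* acting on the joint probability density of the electron position and the electric field. This yields an asymptotically sharp uncertainty principle (Proposition 4), from which both theorems follow.

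The commutator estimate in its proof refines that of [LL]. We also borrow Gaussian smoothing of Fisher information (Stam, Blachman) and the div–curl cancellation (Murat, Tartar). Deducing mass divergence from sharp energy asymptotics is inspired by Lieb and Seiringer's work on the polaron [LS].

Besides standard Fock space facts, we use two published results.

**(H)** [H, Proposition 2.1, Theorem 2.2, Corollary 3.8.] The operators $H_\Lambda$ and $H_\Lambda(p)$ are self-adjoint on their $e=0$ domains, and
$$E_\Lambda(0)\le E_\Lambda(p),\qquad E_\Lambda(0)\le E_\Lambda .$$

**(N)** The sharp Nash inequality [CL]. For $\phi\in H^1(\mathbb R^3)\cap L^1$ with $\|\phi\|_2=1$,
$$
\|\nabla\phi\|_2^2\,\|\phi\|_1^{4/3}\ge C_{\rm N}:=\tfrac32\zeta^2(4\pi/3)^{2/3}(2/5)^{5/3}.
$$
Equality is attained by a nonnegative function and its normalized dilates.

## 2. Preliminaries

### Scaling

Put $R=\Lambda^{1/7}$ and $\delta=R^{-1/6}=\Lambda^{-1/42}$. Dilation gives $H_\Lambda\cong\Lambda^2h$ and $H_\Lambda(p)\cong\Lambda^2h(p/\Lambda)$, where $h$ and $h(p)$ have cutoff $1$ and field energy $R^{-7}H_f$.

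From now on the cutoff is $1$, $R$ is large, and constants $C$ depend only on $e$. We have
$$
\sum_\alpha\|G_{x,\alpha}\|^2=\nu:=\frac1{3\pi^2}. \tag{1}
$$
Set $b=e\nu/2$, $\kappa=c_*e^{4/7}$ and $\lambda(p)=\inf\operatorname{spec}h(p)$. By (H), it suffices to prove
$$
R^2\inf\operatorname{spec}h\le\kappa+C\delta,\qquad R^2\lambda(0)\ge\kappa-C\delta, \tag{2}
$$
$$
\lambda(p)\le\lambda(0)+C\delta|p|^2. \tag{3}
$$

The form domain of $h(p)$ is $D(H_f^{1/2})\cap D(|P_f|)$. A form core is the span $\mathcal F_0$ of the vectors $a^*(g_1)\cdots a^*(g_n)\Omega$, $n\geq 0$, with $\hat g_i$ compactly supported. We write $\langle B\rangle_\xi=\langle\xi,B\xi\rangle$, understood as a quadratic form.

### The variational problem

Infima over $\phi$ are taken over $H^1\cap L^1$ with $\|\phi\|_2=1$. By (N),
$$
\inf_\phi\Big(\tfrac12\|\nabla\phi\|_2^2+b\|\phi\|_1\Big)
=\min_{s>0}\Big(\tfrac12C_{\rm N}s^{-4/3}+bs\Big)
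=\tfrac74\big(\tfrac23C_{\rm N}\big)^{3/7}b^{4/7}=\kappa, \tag{4}
$$
and there is a minimizer $\phi_*\ge0$. For $M>0$ define
$$
\mathcal G(M)=\inf_\phi\Big(\tfrac12\|\nabla\phi\|_2^2+\frac{b^2}{2M}\|\phi\|_1^2\Big).
$$
By scaling and (N), $\mathcal G(M)=\mathcal G(1)M^{-2/5}$ with $\mathcal G(1)>0$. So $\mathcal G$ is convex and decreasing. The arithmetic–geometric mean inequality and (4) give
$$
\mathcal G(M)+M/2\ge\kappa . \tag{5}
$$

### The electric representation

We have $\vartheta\Phi(\omega f)\vartheta^{-1}=\Pi(f)$. Hence the Schrödinger representation rotated by $\vartheta$ identifies $\mathcal F$ with the $L^2$ space of a probability measure, and each $\Pi(f)$ with multiplication by a Gaussian variable. The vector potential generates shifts:
$$
e^{is\Phi(g)}\Pi(f)e^{-is\Phi(g)}=\Pi(f)-s\langle g,f\rangle. \tag{6}
$$

Let $\mathcal E_\alpha(z)=\Pi(G_{z,\alpha})$, the electric field up to sign. For bounded integrable real $w$, define the random variable
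$$
U(w)=\int w(z)|\mathcal E(z)|^2dz .
$$
Fix a real orthonormal basis $(f_j)$ of $\operatorname{Ran}\mathsf P$. By (1) and Dini's theorem,
$$\nu_N(z):=\sum_{j\le N}|f_j(z)|^2\uparrow\nu$$
locally uniformly. The field $\mathcal E^N=\sum_{j\le N}\Pi(f_j)f_j$ satisfies $\mathbb E|\mathcal E(z)-\mathcal E^N(z)|^2\le\nu-\nu_N(z)$. Thus $\int w|\mathcal E^N|^2\to U(w)$ in $L^1$.

By this approximation, the following rules hold for bounded continuous functions of finitely many variables $U(w)$:

* Conjugation by $e^{is\Phi(g)}$ replaces $\mathcal E$ by $\mathcal E-s\mathsf Pg$.
* Conjugation by $e^{ix\cdot P_f}$ replaces $U(w)$ by $U(w(\cdot+x))$.

We compute commutators using an elementary fact.

**(C)** Let $B$ be self-adjoint and $u$ bounded. If $e^{isB}ue^{-isB}$ has a bounded strong derivative $u'$ at $s=0$, then $uD(B)\subset D(B)$ and $i[B,u]=u'$.

To see this, differentiate $e^{isB}u\xi=(e^{isB}ue^{-isB})e^{isB}\xi$.

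### The field energy

Choose a real orthonormal basis $(o_i)$ of $\mathfrak h$ made of bases for the shells $n\le|k|<n+1$. Put $a_i=a(\omega^{1/2}o_i)$. Then
$$
a_i=\frac{\Phi(\omega o_i)+i\Pi(o_i)}{\sqrt2},\qquad
\|H_f^{1/2}\xi\|^2=\sum_i\|a_i\xi\|^2, \tag{7}
$$
and finiteness of the sum characterizes $D(H_f^{1/2})$.

The commutation relations give, for normalized $\xi\in\mathcal F_0$,
$$\|\Pi(f)\xi\|^2+\|\Phi(\omega f)\xi\|^2=2\|a(\omega^{1/2}f)\xi\|^2+\|\omega^{1/2}f\|^2 .$$
Take $f=G_{z,\alpha}$ and use $\sum_\alpha\int|G_{z,\alpha}\rangle\langle G_{z,\alpha}|\,dz=\mathsf P$. For integrable $0\le w\le1$ we obtain
$$
\langle U(w)\rangle_\xi\le2\langle H_f\rangle_\xi+\nu\int w . \tag{8}
$$

## 3. The upper bound on the energy

This bound is essentially due to [LL, BH]. We include a proof in our normalization. Write $\|\cdot\|_{\rm tr}$ and $\|\cdot\|_{\rm HS}$ for the trace and Hilbert–Schmidt norms.

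**Lemma 3.** If $\phi\in H^1$ is real, bounded and normalized, and $\phi\mathsf P$ is trace class, then
$$
\inf\operatorname{spec}h\le\tfrac12\|\nabla\phi\|_2^2+\tfrac e2R^{-7/2}\|\phi\mathsf P\|_{\rm tr}.
$$

*Proof.* Take a real singular value decomposition $\mathsf P\phi\,u_j=s_jv_j$ with $s_j>0$. Since $\phi u_j\in L^1$, each $\hat v_j$ is bounded, so $q_j=\Phi(v_j)$ is defined. Put $t=eR^{7/2}$, and let $\Xi$ be the normalization of
$$\exp\Big(-\frac t2\sum_{j\le N}s_jq_j^2\Big)\Omega .$$

In the state $\Xi$ the $q_j$ are centered Gaussians. For $N'\ge N$, the inverse covariance of $(q_j)_{j\le N'}$ is the vacuum one plus $2t\operatorname{diag}(s_1,\dots,s_N,0,\dots,0)$. Hence
$$
\langle q_j^2\rangle_\Xi\le(2ts_j)^{-1}\quad(j\le N),\qquad
\langle q_j^2\rangle_\Xi\le\langle q_j^2\rangle_\Omega\quad(\text{all }j).
$$
From (7) and $[a_i,q_j]=\langle o_i,v_j\rangle/\sqrt2$ we get
$$\langle H_f\rangle_\Xi=\frac{t^2}2\sum_{j\le N}s_j^2\langle q_j^2\rangle_\Xi\le\frac t4\sum_js_j .$$
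Computing the Hilbert–Schmidt norm of $u\mapsto\Phi(\mathsf P\phi u)\Xi$ in two ways gives
$$
\int\phi(x)^2\langle A(x)^2\rangle_\Xi\,dx=\sum_js_j^2\langle q_j^2\rangle_\Xi .
$$
The same identity for $\Omega$ shows that $\sum_js_j^2\langle q_j^2\rangle_\Omega<\infty$.

Since $\phi$ is real, the term linear in $A$ vanishes in the state $\phi\otimes\Xi$. Its energy is therefore at most
$$
\tfrac12\|\nabla\phi\|_2^2+\Big(\frac{e^2}{4t}+\frac{t}{4R^7}\Big)\sum_js_j+\frac{e^2}2\sum_{j>N}s_j^2\langle q_j^2\rangle_\Omega .
$$
Let $N\to\infty$. ∎

Fix a real Schwartz function $\theta_0$ with $\|\theta_0\|_2=1$ and Fourier support in the unit ball. Put $r=R^{2/3}$ and $\theta=r^{-3/2}\theta_0(\cdot/r)$. If $\mathsf S$ is the projection onto $|k|\le2$, then
$$
\theta^2\mathsf P=(\theta\mathsf P)(\mathsf P\theta\mathsf P)+(\theta\mathsf S)\big((1-\mathsf P)\theta\mathsf P\big).
$$
Here $\|\theta\mathsf P\|_{\rm HS}^2=\nu$ and $\|\theta\mathsf S\|_{\rm HS}\le C$. The symbol of $\mathsf P$ is bounded and of bounded variation, so
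$$
\|(1-\mathsf P)\theta\mathsf P\|_{\rm HS}^2
\le C\iint|\hat\theta(q)|^2\,|\mathsf P(k+q)-\mathsf P(k)|^2\,dk\,dq\le C/r .
$$
Thus $\|\theta^2\mathsf P\|_{\rm tr}\le\nu+CR^{-1/3}$.

Let $\phi_R=R^{-3/2}\phi_*(\cdot/R)$ and $\tilde\phi=\phi_R*\theta^2$. Then
$$\|\nabla\tilde\phi\|_2\le R^{-1}\|\nabla\phi_*\|_2,\qquad \|\tilde\phi-\phi_R\|_2\le Cr/R=CR^{-1/3}.$$
Translation invariance of $\mathsf P$ and the triangle inequality give
$$\|\tilde\phi\mathsf P\|_{\rm tr}\le R^{3/2}\|\phi_*\|_1(\nu+CR^{-1/3}).$$
Lemma 3, applied to $\tilde\phi/\|\tilde\phi\|_2$, and (4) now prove the first inequality in (2).

## 4. An uncertainty principle

Set
$$
\sigma=R^{3/4},\qquad \ell=R^{1/9},\qquad L=\ell\lceil R^{13/12}/\ell\rceil .
$$
For large $R$,
$$
\ell^{-3/2}=\delta,\qquad
L^{-2}+\sigma^{-3}+\frac{\ell}{\delta\sigma^2R}\le\frac{3\delta}{R^2},\qquad
2\sigma^2L^3\le\delta R^5. \tag{9}
$$
Define the kinetic energy and the rescaled electric energy near the electron:
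$$
K(\xi)=\tfrac12\|(P_f+eA(0))\xi\|^2,\qquad
\mathsf M=\delta+R^{-5}U(1_{|z|\le2L}).
$$

**Proposition 4.** If $\xi\in\mathcal F_0$, $\|\xi\|=1$ and $K(\xi)\le2\kappa R^{-2}$, then
$$
R^2K(\xi)\ge\langle\mathcal G(\mathsf M)\rangle_\xi-C\delta .
$$

*Proof.* Let $X$ be a cube of side $L$. Choose a real normalized $\eta\in C_c^\infty(X)$ with $\|\nabla\eta\|_2\le C/L$. Put
$$\Psi(x)=\eta(x)e^{-ix\cdot P_f}\xi,\qquad D=\nabla-ieA(x).$$
Since $A(x)=e^{-ix\cdot P_f}A(0)e^{ix\cdot P_f}$,
$$
\|D\Psi\|^2=2K(\xi)+\|\nabla\eta\|_2^2\le2K(\xi)+C\delta R^{-2}\le CR^{-2}. \tag{10}
$$
Take $N$ so large that $\nu_N\ge(1-\delta)\nu$ on $X$. No constant below depends on $N$ or $\xi$.

**Step 1: a smoothed joint density.** Let $\boldsymbol\Pi=(\Pi(f_j))_{j\le N}$, and let $\gamma$ be the centered Gaussian density on $\mathbb R^N$ with covariance $\sigma^2I$. Define
$$
\rho(x,y)=\langle\Psi(x),\gamma(y-\boldsymbol\Pi)\Psi(x)\rangle .
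$$
This is a smooth probability density, compactly supported in $x$. It decays rapidly in $y$ together with all its derivatives, because $\Psi$ has bounded particle number. It vanishes exactly where $\Psi(x)=0$.

Put
$$g_\alpha(x)=(\langle G_{x,\alpha},f_j\rangle)_{j\le N},\qquad T_\alpha=e\,g_\alpha(x)\cdot\nabla_y .$$
Then $\sum_\alpha|g_\alpha|^2=\nu_N\le\nu$. By (6) and (C),
$$[A_\alpha(x),\gamma(y-\boldsymbol\Pi)]=-i\,g_\alpha(x)\cdot(\nabla\gamma)(y-\boldsymbol\Pi).$$
Writing $\partial_\alpha=\partial/\partial x_\alpha$, we obtain
$$
(\partial_\alpha+T_\alpha)\rho=J_\alpha:=2\operatorname{Re}\langle D_\alpha\Psi(x),\gamma(y-\boldsymbol\Pi)\Psi(x)\rangle . \tag{11}
$$

Write $\|u\|_\rho^2=\iint_{\rho>0}|u|^2/\rho$. Let $q$ be a real polynomial, $\xi'\in\mathcal F$, and $\Psi(x)\neq0$. Cauchy–Schwarz, followed by integration in $y$, gives
$$
\int\frac{|\langle\xi',(q\gamma)(y-\boldsymbol\Pi)\Psi(x)\rangle|^2}{\rho(x,y)}\,dy\le\|\xi'\|^2\int q^2\gamma . \tag{12}
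$$
When $q\gamma$ equals $\gamma$, $c\cdot\nabla\gamma$ or $(c\cdot\nabla)(c'\cdot\nabla)\gamma$, the last integral is at most $1$, $|c|^2\sigma^{-2}$ or $2|c|^2|c'|^2\sigma^{-4}$, respectively.

Apply (12) with $\xi'=D_\alpha\Psi(x)$ and with $\xi'=\Psi(x)$. Using (10), (11) and $\sigma\le R$, we find
$$
\|J\|_\rho\le2\|D\Psi\|,\qquad \|T\rho\|_\rho+\|\nabla_x\rho\|_\rho\le C/\sigma . \tag{13}
$$
Likewise, for bounded $c:X\to\mathbb R^N$,
$$
\|c\cdot\nabla_y\partial_\beta\rho\|_\rho=\|c\cdot\nabla_y(J_\beta-T_\beta\rho)\|_\rho\le C\sigma^{-2}\sup|c| . \tag{14}
$$

**Step 2: the two terms on the left of (11) are almost orthogonal.** Define
$$Z_{x,\alpha\beta}=\omega^{-2}(\partial_\alpha G_{x,\beta}-\partial_\beta G_{x,\alpha}).$$
Its Fourier transform is bounded by $C|k|^{-1}1_{|k|\le1}$, so $\|Z_{x,\alpha\beta}\|\le C$. Put $c_{\alpha\beta}(x)=(\langle Z_{x,\alpha\beta},f_j\rangle)_{j\le N}$. By Bessel's inequality and the identities $\sum_\beta\partial_\beta G_{x,\beta}=0$ and $-\Delta_xG_{x,\alpha}=\omega^2G_{x,\alpha}$,
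$$
|c_{\alpha\beta}|\le C,\qquad c_{\alpha\beta}=-c_{\beta\alpha},\qquad g_\alpha=\sum_\beta\partial_\beta c_{\alpha\beta}.
$$
For $\tau>0$, integration by parts in $x_\beta$ gives
$$
\sum_\alpha\iint T_\alpha\rho\;\partial_\alpha\log(\rho+\tau)
=-e\sum_{\alpha,\beta}\iint(c_{\alpha\beta}\cdot\nabla_y\partial_\beta\rho)\,\frac{\partial_\alpha\rho}{\rho+\tau}.
$$
The term containing $\partial_\alpha\partial_\beta\log(\rho+\tau)$ has vanished by antisymmetry. By (13) and (14), the right side is at most $C\sigma^{-3}$ in absolute value. Let $\tau\downarrow0$ by dominated convergence, and expand the square of (11). This gives
$$
\|D\Psi\|^2\ge\tfrac14\|\nabla_x\rho\|_\rho^2+\tfrac14\|T\rho\|_\rho^2-C\sigma^{-3}. \tag{15}
$$
In particular, by (9) and (10),
$$
\iint|\nabla_x\rho|\le\|\nabla_x\rho\|_\rho\le C/R . \tag{16}
$$

**Step 3: a Hardy inequality in the field variables.** Write $f_y=\sum_{j\le N}y_jf_j$, so that $f_{y,\alpha}(x)=g_\alpha(x)\cdot y$ and $\|f_y\|_2=|y|$. Partition $X$ into cubes $Q$ of side $\ell$. For $x\in Q$, put
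$$
v=\sigma^2+\ell^{-3}\int_Q|f_y(z)|^2dz,\qquad t=|f_y(x)|^2,\qquad s=v+\delta t,\qquad F=\frac{b\,f_y(x)}s .
$$
Expand $\|\tfrac12T\rho+F\rho\|_\rho^2\ge0$ and integrate by parts in $y$ only. We get
$$
\tfrac14\|T\rho\|_\rho^2\ge\iint(T\cdot F-|F|^2)\rho . \tag{17}
$$

We have $T\cdot f_y(x)=e\nu_N(x)\ge2b(1-\delta)$ and $|Tt|\le C\sqrt t$. Also,
$$
|T_\alpha v|=2e\ell^{-3}\Big|\int_Qf_y(z)\cdot f_{g_\alpha(x)}(z)\,dz\Big|\le C\ell^{-3/2}\sqrt v=C\delta\sqrt v .
$$
Hence $|f_y(x)\cdot Ts|\le C\delta(s+t)$. For a suitable constant $C_1$, it follows that
$$
T\cdot F-|F|^2\ge b^2W,\qquad W:=\frac{2-C_1\delta}s-\frac{(1+C_1\delta)t}{s^2}.
$$
Since $s\ge\sigma^2$ and $t\le s/\delta$, we have $|W|\le C/(\delta\sigma^2)$.

Let a bar denote the average over $x\in Q$ at fixed $y$. The function $v$ is constant on $Q$, and $\bar t\le v$. Using Jensen's inequality in the first term of $W$ and $s\ge v$ in the second, we get
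$$
\overline W\ge\frac{2-C_1\delta}{(1+\delta)v}-\frac{1+C_1\delta}v\ge\frac{1-C\delta}v .
$$
By the $L^1$ Poincaré inequality,
$$
\Big|\int_Q(W-\overline W)\rho\,dx\Big|=\Big|\int_QW(\rho-\bar\rho)\,dx\Big|\le\frac{C\ell}{\delta\sigma^2}\int_Q|\nabla_x\rho|\,dx .
$$
Sum over $Q$ and integrate in $y$. By (16) and (9), the total error is at most $C\delta R^{-2}$. Since $\frac14\|\nabla_x\rho\|_\rho^2=\iint|\nabla_x\sqrt\rho|^2$, inequalities (15) and (17) yield
$$
\tfrac12\|D\Psi\|^2\ge(1-C\delta)\iint\Big(\tfrac12|\nabla_x\sqrt\rho|^2+\frac{b^2\rho}{2v}\Big)-C\delta R^{-2}. \tag{18}
$$

**Step 4: minimization at fixed field.** Put
$$M(y)=\int_Xv\,dx=\sigma^2L^3+\int_X|f_y|^2 .$$
For $\phi$ supported in $X$, Cauchy–Schwarz gives $\|\phi\|_1^2\le M(y)\int\phi^2/v$. Apply this to the normalization of $\sqrt{\rho(\cdot,y)}$, which lies in $H^1$ for almost every $y$ by (16). The double integral in (18) is then at least
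$$
\iint\mathcal G(M(y))\rho=\Big\langle\int\mathcal G\big(M(\boldsymbol\Pi+y)\big)\gamma(y)\,dy\Big\rangle_\Psi .
$$
By (9) and $\nu<1$,
$$
\int M(\boldsymbol\Pi+y)\gamma(y)\,dy=\int_X|\mathcal E^N|^2+\sigma^2\int_X(1+\nu_N)\le\int_X|\mathcal E^N|^2+\delta R^5 .
$$
Since $\mathcal G$ is convex and decreasing, the double integral in (18) is at least
$$\Big\langle\mathcal G\Big(\int_X|\mathcal E^N|^2+\delta R^5\Big)\Big\rangle_\Psi .$$
As $N\to\infty$, this converges by bounded convergence to
$$
\big\langle\mathcal G(U(1_X)+\delta R^5)\big\rangle_\Psi
=\int\eta(x)^2\big\langle\mathcal G(U(1_{X-x})+\delta R^5)\big\rangle_\xi\,dx
\ge R^{-2}\langle\mathcal G(\mathsf M)\rangle_\xi .
$$
The last inequality uses $X-x\subset\{|z|\le2L\}$ for $x\in X$.

Insert this bound in (18) and use (10). The factor $1-C\delta$ can be absorbed into the error because $R^2K(\xi)\le2\kappa$. ∎

## 5. Proof of Theorem 1

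Let $0<\tau\le\delta R^{-2}$, and choose a normalized $\xi\in\mathcal F_0$ with
$$\langle h(0)\rangle_\xi\le\lambda(0)+\tau .$$
By (H) and Section 3, $R^2\langle h(0)\rangle_\xi\le\kappa+C\delta$. Thus Proposition 4 applies.

Fix a smooth function $0<w_0\le1$ that equals $1$ for $|z|\le1$ and $\exp(-|z|)$ for $|z|\ge2$. Put
$$
w=w_0(\cdot/2L),\qquad \mathsf M'=R^{-5}U(w1_{|z|>2L})\ge0 .
$$
Since $R^{-5}\int w\le C\delta$, inequality (8) gives
$$R^{-5}\langle H_f\rangle_\xi\ge\tfrac12\langle\mathsf M+\mathsf M'\rangle_\xi-C\delta .$$
Adding Proposition 4, we obtain
$$
R^2\langle h(0)\rangle_\xi\ge\big\langle\mathcal G(\mathsf M)+\tfrac12\mathsf M\big\rangle_\xi+\tfrac12\langle\mathsf M'\rangle_\xi-C\delta . \tag{19}
$$
By (5), the right side is at least $\kappa-C\delta$. This completes (2) and proves Theorem 1. ∎

## 6. Proof of Theorem 2

Keep $\xi$, $\tau$ and $w$ from Section 5. Define $m_0>0$ by $\mathcal G(m_0)=\kappa+1$. The function $\mathcal G(M)+M/2-\kappa$ is nonnegative, and it exceeds $1$ for $M<m_0$. Since the left side of (19) is at most $\kappa+C\delta$,
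$$
\langle1_{\mathsf M<m_0}\rangle_\xi+\langle\mathsf M'\rangle_\xi\le C\delta . \tag{20}
$$
So the electron carries a localized cloud of electric energy. We will give the system momentum by boosting the center of this cloud.

Fix a unit vector $\mathbf u$ and a real $\chi\in C_c^\infty$ equal to $1$ on the unit ball. Define
$$
n(z)=(\mathbf u\cdot z)\chi(z/2L),\qquad
S=\delta R^5+U(w)=R^5(\mathsf M+\mathsf M'),\qquad
Y=\frac{U(n)}S .
$$
We have $|n|\le CLw$ and $|\nabla n|+L|\nabla w|\le Cw$. In particular, $|Y|\le CL$.

**Translations.** The derivative of $e^{isP_{f,\alpha}}Ye^{-isP_{f,\alpha}}$ at $s=0$ is
$$Y_\alpha=\frac{U(\partial_\alpha n)-YU(\partial_\alpha w)}S .$$
Therefore
$$
\mathbf u_\alpha-Y_\alpha=\frac{\mathbf u_\alpha\delta R^5+U(\mathbf u_\alpha w-\partial_\alpha n)+YU(\partial_\alpha w)}S .
$$
Both $\mathbf u_\alpha w-\partial_\alpha n$ and $L\partial_\alpha w$ vanish for $|z|\le2L$ and are bounded in absolute value by $Cw$. Hence
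$$
|\mathbf u_\alpha-Y_\alpha|\le C\Theta,\qquad\Theta:=\frac{\delta+\mathsf M'}{\mathsf M+\mathsf M'}\le1 .
$$
Since $\Theta^2\le1_{\mathsf M<m_0}+(\delta+\mathsf M')/m_0$, estimate (20) gives
$$
\|(\mathbf u_\alpha-Y_\alpha)\xi\|^2\le C\delta . \tag{21}
$$

**Shifts.** The derivative of $Y$ under $\mathcal E\mapsto\mathcal E+s\mathsf Pg$ is $\langle\mathsf Pg,V\rangle$, where $V=2(n-Yw)\mathcal E/S$. For every field configuration with $U(w)<\infty$,
$$
\|V\|_{L^2(\mathbb R^3)}^2\le\frac{CL^2U(w)}{S^2}\le\frac{CL^2}{\delta R^5}\le C\delta . \tag{22}
$$

**The trial state.** Both kinds of derivative of $Y$ are bounded uniformly in the field configuration. By dominated convergence, (C) therefore applies to $e^{itY}$ for $t\in\mathbb R$. It gives
$$
P_{f,\alpha}e^{itY}\xi=e^{itY}(P_{f,\alpha}+tY_\alpha)\xi,\qquad
\Phi(g)e^{itY}\xi=e^{itY}\big(\Phi(g)-t\langle\mathsf Pg,V\rangle\big)\xi .
$$
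Also, $e^{itY}$ commutes with every $\Pi(f)$. Put
$$B_\alpha=\mathbf u_\alpha-Y_\alpha+e\langle G_{0,\alpha},V\rangle,\qquad d_i=2^{-1/2}\langle o_i,\omega\mathsf PV\rangle .$$
Then
$$
(t\mathbf u-P_f-eA(0))_\alpha\, e^{itY}\xi=e^{itY}\big(-(P_f+eA(0))_\alpha+tB_\alpha\big)\xi,
$$
$$
a_ie^{itY}\xi=e^{itY}(a_i-td_i)\xi .
$$
By (21), (22) and $\|\omega\mathsf P\|\le1$,
$$
\sum_\alpha\|B_\alpha\xi\|^2+\sum_i\|d_i\xi\|^2\le C\delta .
$$
In particular, by (7), $e^{itY}\xi$ lies in the form domain.

The second quantization of the parity map $f(z)\mapsto-f(-z)$ reverses $P_f$ and $A(0)$ and preserves $H_f$. Thus $\lambda(p)=\lambda(-p)$. Use $e^{\pm itY}\xi$ as trial states for $h(\pm t\mathbf u)$ and average the two energies. The terms linear in $t$ cancel, leaving
$$
\lambda(t\mathbf u)\le\langle h(0)\rangle_\xi+t^2\Big(\tfrac12\sum_\alpha\|B_\alpha\xi\|^2+R^{-7}\sum_i\|d_i\xi\|^2\Big)
\le\lambda(0)+\tau+C\delta t^2 .
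$$
The constant is independent of $\tau$, $t$ and $\mathbf u$. Letting $\tau\downarrow0$ proves (3). Together with (H), this proves Theorem 2. ∎
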